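\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,total={6.6in,9.7in}]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Covering Stable Minimal Surfaces]{Covering Stable Minimal Surfaces of Arbitrary Genus\\ and Positive Isotropic Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
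We prove that a closed or parabolic branched minimal surface in a Euclidean space or a flat torus is holomorphic if and only if all its finite covers are stable. Genus, codimension and total curvature are unrestricted. This settles the higher-genus case of a theorem of Fraser--Schoen. We also treat the higher-genus counterpart of their application to curvature. In every dimension $n\geq4$, a closed manifold with positive isotropic curvature has vanishing second Betti number, and its fundamental group is word hyperbolic and contains no surface group.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Stability and holomorphicity}
Let $\Sigma$ be a connected Riemann surface and let $\Lambda\subset\R^n$ be a discrete subgroup, possibly trivial. A \emph{branched minimal immersion} $F:\Sigma\to\R^n/\Lambda$ is a nonconstant weakly conformal harmonic map. It is \emph{stable} if the second variation of area is non-negative for all variations compactly supported away from the branch points. It is \emph{covering stable} if $F\circ p$ is stable for every finite unbranched covering $p$ of $\Sigma$. We call $F$ \emph{holomorphic} if $dF$ takes values in a linear subspace $E\subset\R^n$ and is complex linear for a constant orthogonal complex structure on $E$.

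By Wirtinger's inequality, holomorphic maps are covering stable. The study of the converse was begun by Micallef \cite{Mic}. He proved that complete oriented stable minimal surfaces are holomorphic when they are parabolic and lie in $\R^4$, and when they have genus zero and finite total curvature in any $\R^n$. In higher genus stability is not enough. Counterexamples were found by Arezzo--Micallef in flat tori and by Arezzo--Micallef--Pirola in Euclidean space (see \cite{AM,AMP}).

Fraser--Schoen \cite{FS} showed that covering stability restores the conclusion for complete oriented surfaces of genus one and finite total curvature. Sagman--Thalmaier \cite{ST} recovered this result by another method, and also treated a class of genus-zero surfaces of infinite total curvature. The proofs of Micallef and Fraser--Schoen rest on the classification of holomorphic vector bundles in genus zero and one. To our knowledge, the case of genus at least two has remained open.

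\subsection{Positive isotropic curvature}
A Riemannian manifold of dimension $n\geq4$ has \emph{isotropic curvature at least $\kappa$} if
\begin{equation}\label{eq:pic}
R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}\geq\kappa
\end{equation}
for all orthonormal four-frames. Micallef--Moore \cite{MM} introduced the condition $\kappa>0$ and showed that it destabilizes minimal two-spheres. A conjecture of Gromov, Fraser and Schoen predicts that a closed manifold satisfying it has virtually free fundamental group (see \cite{Gro,Fra,FS}).

Minimal tori exclude subgroups isomorphic to $\Z^2$, by Fraser \cite{Fra} and Fraser--Schoen \cite{FS}. These arguments do not reach surface groups of higher genus. The Bochner technique gives $b_2=0$, but only in even dimensions (see \cite{MW,Sea}). Ricci flow with surgery proves the conjecture for $n=4$ and for $n\geq12$ (see \cite{Ham,CTZ,Bre,Hua}), and the underlying pinching estimates have been extended to lower dimensions, including all $n\geq9$ (see \cite{Che}).

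\subsection{Main results and methods}
An open Riemann surface is \emph{parabolic} if it has no Green function. Complete minimal surfaces of finite total curvature are parabolic, and so are proper ones with quadratic area growth.

\begin{theorem}\label{thm:A}
Let $\Sigma$ be a closed or parabolic Riemann surface, of any finite or infinite genus. A branched minimal immersion $F:\Sigma\to\R^n/\Lambda$ is covering stable if and only if it is holomorphic.
\end{theorem}

In particular, each of the examples in \cite{AM,AMP} has an unstable finite cover. The assumption on the conformal type cannot be dropped, since small discs in any minimal surface are stable.

\begin{theorem}\label{thm:B}
Let $M$ be a closed connected Riemannian manifold of dimension $n\geq4$ with positive isotropic curvature. Then the following facts hold.
\begin{enumerate}[(i)]
\item $b_2(M)=0$.
\item $\pi_1(M)$ is word hyperbolic.
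\item No subgroup of $\pi_1(M)$ is isomorphic to the fundamental group of a closed surface of non-positive Euler characteristic.
\end{enumerate}
\end{theorem}

As far as we know, (i) is new in the odd dimensions not reached by Ricci flow, in particular for $n=5$. The same applies to (ii) and to the higher-genus part of (iii) in all dimensions not reached by it, in particular for $n=5,6$. Our proof does not use Ricci flow.

The strategy for Theorem~\ref{thm:A} has a parallel in the recent construction of superminimal surfaces by Caniato \cite{Can}. He too faces a problem which the splitting of vector bundles solves only in genus zero. He replaces the splitting by two steps. He pulls back along covers of high degree, so that the degree pays for the exact matching conditions, and he turns a localized approximate solution into an exact one by a global $\bar\partial$-correction. Our treatment of the second variation has two loosely analogous steps. No theorem of \cite{Can} is needed, and our covers are unbranched, so they have to be built differently.

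The second variation is a quadratic form $Q$ in the differential of the variation field, and it therefore makes sense on all closed $\R^n$-valued one-forms $\eta$. The periods of $\eta$ prevent it from being a variation. In Section~2 we show that on suitable covers of high degree the periods can be removed at a cost of lower order than the degree, provided that the skew matrix $\int\eta^i\wedge\eta^j$ vanishes. In Section~3 we correct a localized Beltrami deformation to a closed form with this property. The resulting value of $Q$ is negative unless $F$ is holomorphic. The expression for $Q$ is that of Ejiri--Micallef \cite{EM}, and Beltrami deformations were used to destabilize minimal surfaces by Markovi\'c--Sagman \cite{MS} and in \cite{ST}.

Theorem~\ref{thm:B} is motivated by the same principle, although its proof in Section~4 is logically independent. Allowing covers of unbounded degree amounts to allowing real multiplicities, so we work directly with real two-chains and with the dual closed two-forms. We approximate the comass by a smooth norm raised to a large power, in the spirit of the $p$-harmonic approximations of \cite{DU}. We then prove a nonlinear Bochner formula, in which the trace is taken with respect to a metric depending on the form. This choice of metric removes the obstruction in odd dimensions. The large power absorbs an exponential weight, which lets us work on infinite covers.

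\subsection{Related open problems}
We do not prove that $\pi_1(M)$ is virtually free. Theorem~\ref{thm:B} does reduce that conjecture, in all dimensions, to group theory. By the theorems of Stallings and Dunwoody, a hyperbolic group which is not virtually free contains a one-ended hyperbolic subgroup. Hence the conjecture would follow from a positive answer to Gromov's question whether every one-ended hyperbolic group contains a surface group.

Our proof of Theorem~\ref{thm:A} gives no useful bound on the degree of an unstable cover. It would be interesting to know whether, for closed surfaces, this degree can be bounded in terms of the genus.

\section{Closed forms as variations on covers of high degree}
In Sections~2 and~3, $\Sigma$ is closed or parabolic and $F:\Sigma\to\R^n/\Lambda$ is a branched minimal immersion. We use the following standard properties of such surfaces (see \cite[Chapter~IV]{AS}).
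\begin{enumerate}[(P1)]
\item There are $\xi_k\in C_c^\infty(\Sigma,[0,1])$ with $\xi_k\to1$ pointwise and $\|d\xi_k\|_{L^2}\to0$.
\item Harmonic functions with finite Dirichlet integral are constant.
\end{enumerate}
Finite covers of $\Sigma$ are again closed or parabolic. The goal of this section is Proposition~\ref{prop:forms}, which extends the stability inequality from exact forms to families of closed forms.

\subsection{The second variation}
A dot denotes the complex-bilinear Euclidean product on $\C^n$. The holomorphic $\C^n$-valued one-form $\phi:=\partial F$ satisfies $\phi\cdot\phi=0$. It spans a line bundle $L\subset\Sigma\times\C^n$, which extends across the branch points. Let $\pi_L$ and $\pi_{\bar L}$ be the Hermitian projections onto $L$ and $\bar L$. For a square-integrable $\C^n$-valued one-form $\zeta$, with $(1,0)$-part $\zeta'$ and $(0,1)$-part $\zeta''$, set
\begin{equation}\label{eq:Q}
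Q(\zeta):=\|\zeta\|^2-2\|\pi_{\bar L}\zeta'\|^2-2\|\pi_L\zeta''\|^2 .
\end{equation}
This Hermitian form is continuous on $L^2$ and invariant under conjugation. Hence $Q(\zeta)=Q(\Re\zeta)+Q(\Im\zeta)$. We use the same letter for the corresponding form on any cover of $\Sigma$.

\begin{lemma}\label{lem:second}
If $F$ is stable, then $Q(dX)\geq0$ for every bounded smooth $X:\Sigma\to\C^n$ with $dX\in L^2$.
\end{lemma}
\begin{proof}
We may assume that $X$ is real. In a coordinate $z=x+iy$, the area element of a map $G$ is $2(|G_z|^4-|G_z\cdot G_z|^2)^{1/2}\,dx\,dy$. If $X$ has compact support away from the branch points, expanding this for $G=F+tX$ gives
\[
\frac{d^2}{dt^2}\Big|_{t=0}\operatorname{Area}(F+tX)=4\int\Big(|X_z|^2-2\frac{|F_z\cdot X_z|^2}{|F_z|^2}\Big)\,dx\,dy=Q(dX).
\]
The general case follows by continuity, using (P1) and logarithmic cutoffs at the branch points.
\end{proof}

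\subsection{Removing the periods}
For a square-integrable $\R^n$-valued one-form $\eta$, define the skew matrix
\[
\A(\eta)^{ij}:=\int_\Sigma\eta^i\wedge\eta^j .
\]
It depends continuously on $\eta$. For closed $\eta$, it does not change when we add the differential of a compactly supported function.

\begin{lemma}\label{lem:fold}
Let $F$ be covering stable. If $\eta$ is a smooth, closed, compactly supported $\R^n$-valued one-form with $\A(\eta)=0$, then $Q(\eta)\geq0$.
\end{lemma}
\begin{proof}
We divide the proof into two steps.

\medskip\noindent
\textbf{Step 1: a normal form}.
Choose a compact connected subsurface $S$ containing the support of $\eta$ in its interior, such that each boundary circle of $S$ separates $\Sigma$. If $\Sigma$ is closed, take $S=\Sigma$. Cap the boundary circles with discs to obtain a closed surface $\hat S$ of genus $k$, and extend $\eta$ by zero.

Since $\A(\eta)=0$, the classes of the components of $\eta$ lie in a Lagrangian subspace of $H^1(\hat S;\R)$. Rational Lagrangian subspaces are dense, so this subspace is carried to a rational one by symplectic maps arbitrarily close to the identity. We may therefore assume that it is rational, after adding to $\eta$ an arbitrarily small closed form supported in the interior of $S$. This is harmless because $Q$ is continuous.

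The group $\operatorname{Sp}(2k,\Z)$ acts transitively on rational Lagrangian subspaces, and its elements are induced by diffeomorphisms of $\hat S$ (see \cite[Chapter~6]{FM}). Our subspace is thus spanned by the duals of $k$ disjoint simple closed curves, which we isotope off the caps. Let $A_1,\dots,A_k\subset S$ be disjoint closed annuli around them. Let $\chi_j:A_j\to[0,1]$ be smooth, equal to $0$ near one boundary circle and to $1$ near the other. Extending $d\chi_j$ by zero, we have
\[
\eta=\sum_{j=1}^kv_j\,d\chi_j+dX_0,\qquad v_j\in\R^n,
\]
on $\hat S$. The function $X_0$ is constant on each cap. Each component of $\Sigma\smallsetminus S$ has only one boundary circle, so $X_0|_S$ extends by constants to a bounded function on $\Sigma$. The formula then holds on $\Sigma$.

\medskip\noindent
\textbf{Step 2: the covers}.
For $N\geq1$, let $I_N:=\{1,\dots,N\}^k\times\{\pm1\}$. For $j=1,\dots,k$ define
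\[
s_j(y,\varepsilon):=\begin{cases}(y+\varepsilon e_j,\varepsilon)&\text{if }1\leq y_j+\varepsilon\leq N,\\ (y,-\varepsilon)&\text{otherwise.}\end{cases}
\]
Each $s_j$ is a permutation of $I_N$, consisting of cycles of length $2N$. Take copies of $\Sigma\smallsetminus\bigcup_j\operatorname{int}A_j$ indexed by $I_N$, which we call sheets. For each $j$ and each $(y,\varepsilon)$, attach a copy of $A_j$. Glue its boundary circle with $\chi_j=0$ to the sheet $(y,\varepsilon)$, and the other circle to the sheet $s_j(y,\varepsilon)$. Since the annuli are disjoint, the permutations need not satisfy any relation. We obtain an unbranched cover of degree $2N^k$, possibly disconnected.

Write $yv:=\sum_jy_jv_j$. Define $X:=yv+\varepsilon X_0$ on the sheet $(y,\varepsilon)$. On the copy of $A_j$ starting from this sheet, set
\[
X:=\begin{cases}yv+\varepsilon(\chi_jv_j+X_0)&\text{if }1\leq y_j+\varepsilon\leq N,\\ yv+\varepsilon(1-2\chi_j)X_0&\text{otherwise.}\end{cases}
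\]
These definitions match, so $X$ is smooth and bounded, and $dX$ has compact support. We have $dX=\pm\eta$ everywhere except on the $2kN^{k-1}$ annuli of the second kind. On each of those, $dX$ is bounded independently of $N$. Applying Lemma~\ref{lem:second} to every component of the cover gives
\[
0\leq Q(dX)=2N^kQ(\eta)+O(N^{k-1}).
\]
Letting $N\to+\infty$ proves the lemma.
\end{proof}

The next statement allows the matrices $\A$ of several forms to cancel one another.

\begin{proposition}\label{prop:forms}
Let $F$ be covering stable and let $\Sigma$ have genus at least two. If $\eta_1,\dots,\eta_m$ are closed square-integrable $\R^n$-valued one-forms with $\sum_u\A(\eta_u)=0$, then $\sum_uQ(\eta_u)\geq0$.
\end{proposition}
\begin{proof}
We divide the proof into three steps.

\medskip\noindent
\textbf{Step 1: reduction to compact support}.
Smooth compactly supported closed forms are dense among closed $L^2$-forms. Indeed, a closed $L^2$-form $\alpha$ orthogonal to all of them is harmonic, and $*\alpha$ has no periods. By (P2), $\alpha=0$.

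Approximate each $\eta_u$ in this way. The sum of the matrices $\A$ becomes a small skew matrix $(\epsilon^{ij})$. Fix compactly supported closed scalar forms $\alpha,\beta$ with $\int\alpha\wedge\beta=1$. For each $i<j$, append to the family the form $|\epsilon^{ij}|^{1/2}(\alpha e_i\pm\beta e_j)$, with the sign that cancels $\epsilon^{ij}$. The appended forms tend to zero in $L^2$. We may thus assume that all $\eta_u$ are smooth and compactly supported.

\medskip\noindent
\textbf{Step 2: a curve with vanishing periods}.
Choose two disjoint handles in $\Sigma$. Let $\Sigma_1$ be the connected double cover obtained by cutting along a nonseparating curve in the first handle. The second handle has two disjoint lifts, and they lie in a subsurface of genus two with connected boundary. Let $a',a''$ be the two lifts of a nonseparating curve in the second handle. The primitive class $a'-a''$ is represented in that subsurface by a nonseparating simple closed curve $\gamma$. The image of $\gamma$ in $\Sigma$ is null-homologous.

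Pull the forms back to $\Sigma_1$, which doubles both $Q$ and $\A$. Their periods on $\gamma$ vanish. Hence
\[
\eta_u=\tilde\eta_u+dY_u,
\]
where $Y_u$ has compact support and $\tilde\eta_u$ vanishes on a fixed annulus $A$ around $\gamma$.

\medskip\noindent
\textbf{Step 3: a cyclic cover}.
Join $mN$ copies of $\Sigma_1\smallsetminus A$ in a cycle by copies of $A$. Divide this cyclic cover into $m$ consecutive blocks of $N$ sheets. Let $\tilde\eta$ equal $\tilde\eta_u$ on the $u$-th block and vanish on the annuli. Let $Y$ equal $Y_u$ on the $u$-th block, and interpolate with a fixed cutoff on the $m$ annuli between blocks. The closed form $\eta:=\tilde\eta+dY$ satisfies
\[
\A(\eta)=N\sum_u\A(\eta_u)=0,\qquad Q(\eta)=N\sum_uQ(\eta_u)+O(1).
\]
The pullback of $F$ to this cover is covering stable, so $Q(\eta)\geq0$ by Lemma~\ref{lem:fold}. We conclude by letting $N\to+\infty$.
\end{proof}

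\section{Holomorphicity of covering stable surfaces}
We now produce closed forms to which Proposition~\ref{prop:forms} applies. The starting point is a consequence of \eqref{eq:Q}: if $\zeta''$ takes values in $L$, then
\begin{equation}\label{eq:QL}
Q(\zeta)=\|\zeta'\|^2-\|\zeta''\|^2-2\|\pi_{\bar L}\zeta'\|^2 .
\end{equation}

\subsection{A global \texorpdfstring{$\bar\partial$}{del-bar}-correction}
For a square-integrable $\C^n$-valued one-form $\zeta$, define the Hermitian matrix $H(\zeta)^{jk}:=i\int_\Sigma\zeta^j\wedge\overline{\zeta^k}$. Then
\begin{equation}\label{eq:H}
\tr H(\zeta)=\|\zeta'\|^2-\|\zeta''\|^2,\qquad \Im H(\zeta)=\A(\Re\zeta)+\A(\Im\zeta).
\end{equation}

\begin{lemma}\label{lem:dbar}
Let $\theta$ be a holomorphic one-form on $\Sigma$ of unit $L^2$-norm. Let $\beta$ be a square-integrable $\C^n$-valued $(0,1)$-form, and set $w:=\langle\beta,\bar\theta\rangle_{L^2}\in\C^n$. For every $\hat w\in\C^n$ there exists a closed square-integrable form $\zeta$ such that
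\[
\zeta''=\beta,\qquad H(\zeta)=\hat w\hat w^*-ww^* .
\]
\end{lemma}
\begin{proof}
Complete $\theta_1:=\theta$ to an orthonormal basis $\{\theta_a\}$ of the space of holomorphic $L^2$-forms. By Weyl's lemma, the $\bar\theta_a$ span the orthogonal complement of $\bar\partial C_c^\infty$ among $(0,1)$-forms. Thus
\[
\beta=\lim_{k\to\infty}\bar\partial X_k+\sum_aw_a\bar\theta_a,\qquad X_k\in C^\infty_c(\Sigma,\C^n),\quad w_1=w.
\]
Since $\|\partial X\|=\|\bar\partial X\|$ for compactly supported $X$, the forms $dX_k$ converge in $L^2$. Set
\[
\zeta:=\lim_{k\to\infty}dX_k+\sum_aw_a\bar\theta_a+\hat w\,\theta_1+\sum_{a\geq2}w_a\theta_a .
\]
This form is closed and $\zeta''=\beta$. By Stokes' theorem, the limit of exact forms does not contribute to $H(\zeta)$. A term $v\theta_a$ contributes $vv^*$ and a term $v\bar\theta_a$ contributes $-vv^*$. There are no cross terms, so the contributions with $a\geq2$ cancel.
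\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
\begin{proof}
A holomorphic map and all its covers are calibrated by a constant two-form, so they are stable.

Conversely, let $F$ be covering stable, and let $W\subset\C^n$ be the complex span of the values of $\phi$. It suffices to show that $w\cdot w=0$ for all $w\in W$. Indeed, $W$ and $\overline W$ are then orthogonal. Multiplication by $i$ on $W$ and by $-i$ on $\overline W$ defines an orthogonal complex structure on $(W\oplus\overline W)\cap\R^n$, and $dF=\phi+\bar\phi$ is complex linear for it.

\medskip\noindent
\textbf{Step 1: genus zero}.
Here no cover is needed (compare \cite{Mic,ST}). Since $\phi\neq0$, the surface is open, and by Koebe's theorem it is a domain in $\C$. For $\mu\in C_c^\infty(\Sigma,\C)$, let $X$ be the Cauchy transform of $\mu F_z$. Then $X$ is bounded, $X_{\bar z}=\mu F_z$, and $\|\partial X\|_{L^2(\C)}=\|\bar\partial X\|_{L^2(\Sigma)}$. Lemma~\ref{lem:second} and \eqref{eq:QL} force $F_z\cdot X_z=0$ on $\Sigma$. For $z$ outside the support of $\mu$, this reads
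\[
\int_\Sigma\mu(t)\,\frac{F_z(z)\cdot F_z(t)}{(z-t)^2}\,dA(t)=0 .
\]
As $\mu$ is arbitrary, $F_z(z)\cdot F_z(t)=0$ for all $z,t\in\Sigma$, as required.

\medskip\noindent
\textbf{Step 2: genus one}.
If $\Sigma$ is closed, $\phi$ is a constant multiple of a scalar form, and $W$ is an isotropic line.

If $\Sigma$ is open, it contains a one-holed torus $T$. Sending two generators of $\pi_1(T)$ to distinct transpositions in $S_3$ defines a triple cover of $T$ with connected boundary, hence of genus two. A proper ray from $\partial T$ to infinity defines a cyclic triple cover of $\Sigma\smallsetminus\operatorname{int}T$ which is connected over $\partial T$. Gluing the two gives a finite cover of $\Sigma$ of genus at least two. The space $W$ is unchanged, so we are reduced to the next step.

\medskip\noindent
\textbf{Step 3: genus at least two}.
Suppose that $w\in W$ satisfies $w\cdot w\neq0$. Since the genus is positive, there is a holomorphic one-form $\theta$ of unit norm. Consider the vectors $\langle\beta,\bar\theta\rangle_{L^2}$, where $\beta=\mu\phi$ and $\mu$ is a compactly supported Beltrami differential. They fill $W$, because a linear functional $\ell$ annihilating all of them satisfies $\ell(\phi)\,\theta\equiv0$. Choose $\beta=\mu\phi$ with $\langle\beta,\bar\theta\rangle_{L^2}=w$.

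Write $w=e^{i\vartheta}(x+iy)$ with $x,y\in\R^n$ orthogonal and $|x|>|y|$. If $y=0$, set $\hat w:=0$. Otherwise set $\hat w:=rx+ir^{-1}y$, where $r^2=|y|/|x|$. In both cases
\[
\Im(\hat w\hat w^*)=yx^T-xy^T=\Im(ww^*),\qquad|\hat w|^2=2|x||y| .
\]
Let $\zeta$ be given by Lemma~\ref{lem:dbar}. By \eqref{eq:H}, $\A(\Re\zeta)+\A(\Im\zeta)=0$. Proposition~\ref{prop:forms} therefore gives $Q(\zeta)\geq0$. On the other hand, \eqref{eq:QL} and \eqref{eq:H} give
\[
Q(\zeta)\leq\tr H(\zeta)=-(|x|-|y|)^2<0 .
\]
This contradiction completes the proof.
\end{proof}

\begin{remark}
A non-orientable branched minimal surface in $\R^n/\Lambda$ whose orientation cover is closed or parabolic is never covering stable. The deck involution exchanges $\phi$ and $\bar\phi$, so $W=\overline W$ cannot be isotropic.
\end{remark}

\section{A linear isoperimetric inequality under positive isotropic curvature}
The purpose of this section is to prove Theorem~\ref{thm:B}. We first establish two pointwise inequalities. We then combine them in a weighted Bochner estimate, from which the topological statements follow.

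We work in orthonormal frames and sum over repeated tensor indices. Two-forms are identified with skew matrices, with $\langle\omega,\omega'\rangle=\frac12\omega_{ij}\omega'_{ij}$. The sectional curvatures are $R_{ijij}$, so that
\[
[\nabla_l,\nabla_i]\,\omega_{jk}=R_{lijm}\omega_{mk}+R_{likm}\omega_{jm}.
\]

\subsection{Two pointwise inequalities}
Let $\mathcal D$ be the set of skew matrices $\sigma$ with $\Id+\sigma^2>0$. This is the open unit ball of the comass. On $\mathcal D$ define
\[
G:=(\Id+\sigma^2)^{-1}\geq\Id,\qquad\tau:=\sigma G,\qquad\Psi:=\tfrac14\log\det G .
\]
The gradient of $\Psi$ is $\tau$. We write $DG$ and $D\tau$ for the differentials at $\sigma$.

\begin{lemma}\label{lem:grad}
At every $\sigma\in\mathcal D$, the Hessian $D\tau$ of $\Psi$ is positive definite. Moreover, the quadratic form
\[
\mathcal Q(y):=G_{ij}\langle D\tau(y_i),y_j\rangle-\tau_{lk}\,DG(y_l)_{ij}\,y_{i;jk}
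\]
is positive definite on the space of tensors $y_{i;jk}$ which are skew in $j,k$ and have vanishing cyclic sum. Here $y_i$ denotes the skew matrix $(y_{i;jk})_{j,k}$.
\end{lemma}
\begin{proof}
Choose a unitary basis $\{v_a\}$ of $\C^n$ with $\sigma v_a=ih_av_a$, where $|h_a|<1$. Put $g_a:=(1-h_a^2)^{-1}$, and extend all tensors complex-multilinearly. For a skew matrix $\delta$ we have $DG(\delta)=-G(\sigma\delta+\delta\sigma)G$ and $D\tau(\delta)=\delta G+\sigma DG(\delta)$. Hence
\begin{align*}
DG(\delta)(v_a,v_b)&=i(h_a-h_b)\,g_ag_b\,\delta(v_a,v_b),\\
D\tau(\delta)(v_a,v_b)&=(1-h_ah_b)\,g_ag_b\,\delta(v_a,v_b).
\end{align*}
The second formula proves the first assertion.

Set $x_{c;ab}:=y(v_c;v_a,v_b)$ and $g_{abc}:=g_ag_bg_c$. All sums below run over $a,b,c$. The first term of $\mathcal Q$ equals
\[
\tfrac12\sum g_{abc}(1-h_ah_b)|x_{c;ab}|^2 .
\]
Since $\tau=\sum_aih_ag_av_av_a^*$, the term subtracted from it is
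\begin{align*}
B&=\sum g_{abc}\,h_a(h_c-h_b)\,x_{a;bc}\,\overline{x_{b;ca}}\\
&=\tfrac12\sum g_{abc}\,h_a(h_c-h_b)\,x_{a;bc}\,\overline{(x_{b;ca}-x_{c;ab})},
\end{align*}
where we symmetrized in $b,c$. Now $B$ is real and $x_{a;bc}=-x_{b;ca}-x_{c;ab}$. Therefore
\begin{align*}
B&=\tfrac12\sum g_{abc}\,h_a(h_c-h_b)\big(|x_{c;ab}|^2-|x_{b;ca}|^2\big)\\
&=\sum g_{abc}\,h_a(h_c-h_b)|x_{c;ab}|^2
=\tfrac12\sum g_{abc}\big(h_c(h_a+h_b)-2h_ah_b\big)|x_{c;ab}|^2 .
\end{align*}
Subtracting, we obtain
\[
\mathcal Q(y)=\tfrac14\sum g_{abc}\big[(1+h_c)(1-h_a)(1-h_b)+(1-h_c)(1+h_a)(1+h_b)\big]|x_{c;ab}|^2 .
\]
All the coefficients are positive.
\end{proof}

\begin{lemma}\label{lem:curv}
Let $n\geq4$ and $\kappa,K>0$. There exists $t>0$ with the following property. If a curvature tensor satisfies \eqref{eq:pic} and $|R|\leq K$, then
\[
\mathcal R(\sigma):=-\tau_{lk}G_{ij}\big(R_{lijm}\sigma_{mk}+R_{likm}\sigma_{jm}\big)\geq1\qquad\text{whenever }\Psi(\sigma)=t .
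\]
\end{lemma}
\begin{proof}
Choose an orthonormal frame in which $\sigma=\sum_a\lambda_a\,e_{2a-1}\wedge e_{2a}$ with $1>\lambda_1\geq\lambda_2\geq\dots\geq0$. Put $g_a:=(1-\lambda_a^2)^{-1}$. For $a\neq b$, let $S_{ab}$ be the sum of the four sectional curvatures $R_{ijij}$ with $i\in\{2a-1,2a\}$ and $j\in\{2b-1,2b\}$. Let $P_{ab}:=R(e_{2a-1},e_{2a},e_{2b-1},e_{2b})$. If $n$ is odd, let $T_a$ be the sum of the sectional curvatures of the planes $e_{2a-1}\wedge e_n$ and $e_{2a}\wedge e_n$. If $n$ is even, let $T_a:=0$.

By the first Bianchi identity,
\[
\mathcal R(\sigma)=\tau_{lk}\sigma_{mk}G_{ij}R_{limj}-\tfrac12\tau_{lk}\tau_{im}R_{lkim}.
\]
The curvatures of the planes $e_{2a-1}\wedge e_{2a}$ cancel, and we are left with
\begin{equation}\label{eq:R}
\mathcal R(\sigma)=\sum_{a<b}g_ag_b\big[(\lambda_a^2+\lambda_b^2)S_{ab}-4\lambda_a\lambda_bP_{ab}\big]+\sum_ag_a\lambda_a^2T_a .
\end{equation}
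By \eqref{eq:pic}, $S_{ab}\pm2P_{ab}\geq\kappa$. Each bracket in \eqref{eq:R} is thus at least $\kappa(\lambda_a^2+\lambda_b^2)$.

We claim that
\begin{equation}\label{eq:odd}
(1+\lambda^2)S_{12}-4\lambda P_{12}+(1-\lambda^2)T_1\geq\kappa\qquad\forall\,\lambda\in[0,1].
\end{equation}
Without the last term this was just observed, which settles even $n$. For odd $n$, consider $z:=e_1+ie_2$ and
\[
w:=(1+\lambda)(e_3+ie_4)+2i\sqrt{1-\lambda^2}\,e^{i\vartheta}e_n+(1-\lambda)e^{2i\vartheta}(e_3-ie_4).
\]
The vector $w$ is isotropic and orthogonal to $e_1,e_2$, and $|w|^2=8$. So \eqref{eq:pic} gives $R(z,w,\bar z,\bar w)\geq4\kappa$. Averaging over $\vartheta$ yields
\[
(1+\lambda)^2(S_{12}-2P_{12})+(1-\lambda)^2(S_{12}+2P_{12})+4(1-\lambda^2)T_1\geq4\kappa,
\]
that is, $(1+\lambda^2)S_{12}-4\lambda P_{12}+2(1-\lambda^2)T_1\geq2\kappa$. Taking the mean with the inequality that has no $T_1$ proves \eqref{eq:odd}.

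As $t\to+\infty$, we have $\lambda_1\to1$ uniformly on $\{\Psi=t\}$. In \eqref{eq:R}, the terms involving $S_{12}$, $P_{12}$ and $T_1$ add up to
\[
g_1g_2\big[(\lambda_1^2+\lambda_2^2)S_{12}-4\lambda_1\lambda_2P_{12}+\lambda_1^2(1-\lambda_2^2)T_1\big].
\]
By \eqref{eq:odd}, this is at least $\frac\kappa2g_1g_2$ for large $t$. The other brackets are non-negative, and the terms with $T_a$, $a\geq2$, are at least $-C(n,K)g_2$ in total. Since $g_1\to+\infty$ and $g_2\geq1$, the lemma follows.
\end{proof}

\subsection{A weighted Bochner estimate}
\begin{proposition}\label{prop:bochner}
Let $M$ be a complete connected Riemannian manifold of dimension $n\geq4$ with $|R|\leq K$ and isotropic curvature at least $\kappa>0$. For every $A>0$ there is $C=C(n,K,\kappa,A)$ with the following property. Let $\rho>0$ be integrable and locally Lipschitz, with $|\nabla\rho|\leq A\rho$. Let $T$ be a smooth compactly supported two-form with $|d^*T|\leq\rho$. Then
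\[
\Big|\int_M\langle\omega_0,T\rangle\Big|\leq C\|\omega_0\|_{L^\infty}\int_M\rho
\]
for every bounded closed two-form $\omega_0$.
\end{proposition}
\begin{proof}
Fix $t$ as in Lemma~\ref{lem:curv}. By Lemma~\ref{lem:grad}, the set $\{\Psi\leq t\}\subset\mathcal D$ is a smooth convex body with positively curved boundary. It is the unit ball of an $\operatorname{O}(n)$-invariant norm $N$, smooth away from the origin. For $\omega\neq0$, put $\sigma:=\omega/N(\omega)$. The gradient of $N$ at $\omega$ is $b\,\tau(\sigma)$, where $b:=\langle\tau,\sigma\rangle^{-1}$ lies between two positive constants.

For an exponent $q>2$ to be chosen in Step~3, set
\[
f(r):=\frac{r^2}2+\frac{r^q}q,\qquad\Phi(\omega):=f(N(\omega)).
\]
Then $\Phi$ is $C^1$, and away from the origin its Hessian is comparable to $(1+|\omega|)^{q-2}\Id$.

\medskip\noindent
\textbf{Step 1: a variational problem}.
Minimize the coercive convex functional $\int\rho\,\Phi(\omega)-\int\langle T,\omega\rangle$ over weakly closed two-forms in $L^q(\rho)$. Let $\omega$ be the minimizer and let $\eta$ be the gradient of $\Phi$ at $\omega$. Then
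\begin{equation}\label{eq:EL}
\int_M\rho\langle\eta,\omega'\rangle=\int_M\langle T,\omega'\rangle\qquad\text{for all closed }\omega'\in L^q(\rho).
\end{equation}
Since $\rho$ is integrable, we may take $\omega'=\omega_0$. Also $|\eta|\leq C(1+N^q)$, where $N=N(\omega)$. It is therefore enough to prove that
\begin{equation}\label{eq:goal}
\int_M\rho N^q\leq C\int_M\rho .
\end{equation}
Taking $\omega'$ exact in \eqref{eq:EL} gives
\begin{equation}\label{eq:div}
\nabla_l(\rho\,\eta_{lk})=\nabla_lT_{lk}=:\gamma_k,\qquad|\gamma|\leq\rho .
\end{equation}

We need the usual first regularity estimate. In a coordinate ball, write $\omega=d\beta$ with $\beta\in W^{1,q}$. Let $\Delta_h$ be a coordinate difference quotient and $\xi$ a cutoff. Test \eqref{eq:EL} with $\omega'=d\Delta_{-h}(\xi^2\Delta_h\beta)$. The operator $\Delta_h$ commutes with $d$, the coefficients are Lipschitz in the base point, and $\gamma$ is smooth. The two-sided Hessian bound and Young's inequality then give
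\[
\int\xi^2\big(1+|\omega|+|\omega(\cdot+h)|\big)^{q-2}|\Delta_h\omega|^2\leq C\big(1+\|\beta\|_{W^{1,q}}^q\big),
\]
with a constant depending on the ball but not on $h$. Hence $\omega\in W^{1,2}_{\rm loc}$ and
\begin{equation}\label{eq:reg}
(1+N)^{q-2}|\nabla\omega|^2\in L^1_{\rm loc}.
\end{equation}
In particular $\eta\in W^{1,1}_{\rm loc}$, and both $d\omega=0$ and \eqref{eq:div} hold almost everywhere.

\medskip\noindent
\textbf{Step 2: the Bochner identity}.
Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=0$ on $[0,2]$ and $\chi=1$ on $[3,\infty)$. Define
\[
P:=\Id+\chi(N)\big(G(\sigma)-\Id\big)\geq\Id .
\]
For every compactly supported tensor $\Theta\in W^{1,2}$, approximation by smooth tensors gives
\begin{equation}\label{eq:comm}
\int_M\nabla_i\Theta_{lkij}\nabla_l\omega_{jk}-\nabla_l\Theta_{lkij}\nabla_i\omega_{jk}=\int_M\Theta_{lkij}\big(R_{lijm}\omega_{mk}+R_{likm}\omega_{jm}\big).
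\end{equation}
We apply this to $\Theta_{lkij}=\xi^2\rho\,\eta_{lk}P_{ij}$, where $\xi$ is Lipschitz with compact support and $0\leq\xi\leq1$. To justify this, first multiply $\Theta$ by $\psi(N/r)$, where $\psi=1$ on $[0,1]$ and $\psi=0$ on $[2,\infty)$. The terms containing $\psi'$ are bounded by a multiple of $\xi^2\rho N^{q-2}|\nabla\omega|^2$ and are supported in $\{N\geq r\}$. By \eqref{eq:reg}, they disappear as $r\to+\infty$.

Since $\Theta$ is skew in $l,k$ and $d\omega=0$, we may replace $\nabla_l\omega_{jk}$ by $\frac12\nabla_j\omega_{lk}$ in the first term of \eqref{eq:comm}. In the second term we use \eqref{eq:div}. This gives
\begin{equation}\label{eq:int}
\int_M\xi^2\rho\,\mathcal E\leq C\int_M\xi^2\rho\,|\nabla\omega|+C\int_M\xi|\nabla\xi|\,\rho\,f'(N)|\nabla\omega|,
\end{equation}
where
\begin{align*}
\mathcal E&:=\tfrac12\nabla_i(P_{ij}\eta_{lk})\nabla_j\omega_{lk}-\eta_{lk}\nabla_lP_{ij}\nabla_i\omega_{jk}+\frac{\nabla_i\rho}{\rho}P_{ij}\langle\eta,\nabla_j\omega\rangle+\mathcal R_P,\\
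\mathcal R_P&:=-\eta_{lk}P_{ij}\big(R_{lijm}\omega_{mk}+R_{likm}\omega_{jm}\big).
\end{align*}

\medskip\noindent
\textbf{Step 3: a pointwise lower bound}.
Write $y:=\nabla\omega$ and $s:=\nabla N$, so that $|s|\leq C|y|$. Consider first the set $\{N>2\}$, and let all constants be independent of $q$ for the moment. On this set,
\[
\eta=f'(N)\,b\,\tau,\qquad\langle\eta,y_j\rangle=f'(N)s_j,\qquad N\nabla_i\sigma=y_i-s_i\sigma .
\]
Differentiating $\eta$ and $P$, we obtain
\begin{align*}
\langle\nabla_i\eta,y_j\rangle&=f''s_is_j+\frac{f'}N\Big(b\,\langle D\tau(y_i),y_j\rangle+O(|s||y|)\Big),\\
\nabla_lP&=\frac1N\Big(\chi\,DG(y_l)+O(|s|)\Big).
\end{align*}
In the first line, the derivative of $b$ is multiplied by $\langle\tau,y_j\rangle=s_j/b$, and so belongs to the error term. For the same reason, $(\nabla_iP_{ij})\langle\eta,y_j\rangle=\frac{f'}NO(|s||y|)$. Consequently,
\[
\mathcal E=f''P_{ij}s_is_j+\frac{f'}N\Big(b\chi\,\mathcal Q(y)+b(1-\chi)\langle D\tau(y_i),y_i\rangle+O(|s||y|)+O(AN|s|)\Big)+\mathcal R_P .
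\]
The tensor $y$ has vanishing cyclic sum, and $\sigma$ ranges over the compact set $\{\Psi=t\}$. By Lemma~\ref{lem:grad}, the two quadratic terms in $y$ add up to at least $c|y|^2$. Where $N\geq3$, Lemma~\ref{lem:curv} gives $\mathcal R_P=f'Nb\,\mathcal R(\sigma)\geq cf'N$. Finally, $Nf''\geq\frac{q-1}2f'$ for $N\geq1$. Hence, on $\{N\geq3\}$,
\[
\mathcal E\geq\frac{f'}N\Big(c|y|^2+cN^2+\frac{q-1}2|s|^2-C|s||y|-CAN|s|\Big).
\]
We now fix $q$ so large that the two negative terms are absorbed, leaving $\frac c2(|y|^2+N^2)$ in the parentheses. From here on, constants may depend on $q$.

On $\{2<N<3\}$ the same computation gives $\mathcal E\geq c|y|^2-C$, because $\mathcal R_P$ is bounded there. On $\{N\leq2\}$ we have $P=\Id$ and $\nabla P=0$ almost everywhere. There the first term of $\mathcal E$ is the Hessian of $\Phi$ evaluated on $y$, and again $\mathcal E\geq c|y|^2-C$. In all cases,
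\begin{equation}\label{eq:E}
\mathcal E\geq c(1+N)^{q-2}|\nabla\omega|^2+cN^q-C\qquad\text{almost everywhere.}
\end{equation}

\medskip\noindent
\textbf{Step 4: conclusion}.
Insert \eqref{eq:E} into \eqref{eq:int}. By Young's inequality and \eqref{eq:reg}, the terms containing $\nabla\omega$ can be absorbed. We get
\[
\int_M\xi^2\rho N^q\leq C\int_M\rho+C\int_M|\nabla\xi|^2\rho\,(1+N^q).
\]
Since $M$ is complete, we may let $\xi\to1$ with $\|\nabla\xi\|_{L^\infty}\to0$. As $\omega\in L^q(\rho)$, this proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
\begin{proof}
Fix a smooth triangulation of $M$, and lift it to a connected cover $\hat M$.

\medskip\noindent
\textbf{Step 1: a simplicial inequality}.
We claim that
\begin{equation}\label{eq:iso}
|u(B)|\leq C\|u\|_{\ell^\infty}\|\partial B\|_{\ell^1}
\end{equation}
for every bounded real simplicial two-cocycle $u$ on $\hat M$ and every finite real two-chain $B$.

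Lift a smooth partition of unity subordinate to the open stars of the vertices of $M$. The associated Whitney form of $u$ is a smooth closed two-form $\omega_0$ with $\|\omega_0\|_{L^\infty}\leq C\|u\|_{\ell^\infty}$ and $\int_B\omega_0=u(B)$ (see \cite[Chapter~6]{SiT}).

Next we smooth $B$. Composing the flows of finitely many vector fields which span $TM$ gives diffeomorphisms $\varphi_v$, for $v$ in a small Euclidean ball, such that $v\mapsto\varphi_v(x)$ is a submersion for every $x$. They lift to $\hat M$. The average of the currents $(\varphi_v)_*B$ against a smooth compactly supported probability density is represented by a smooth compactly supported two-form $T$. By the homotopy formula,
\[
\Big|\int\langle\omega_0,T\rangle-u(B)\Big|\leq C\|u\|_{\ell^\infty}\|\partial B\|_{\ell^1}.
\]
Write $\partial B=\sum_eb_e\,e$. Averaging commutes with the boundary, and the average of an edge $e$ is uniformly bounded and supported within a fixed distance of $e$. Choose $A$ larger than the exponential volume growth rate given by the Bishop--Gromov inequality. Fix $x_0\in\hat M$ and $\epsilon>0$. Then
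\[
|d^*T|\leq\rho:=\epsilon\,e^{-A\dist(\cdot,x_0)}+C\sum_e|b_e|\,e^{-A\dist(\cdot,e)} .
\]
We have $|\nabla\rho|\leq A\rho$ and $\int\rho\leq C(\epsilon+\|\partial B\|_{\ell^1})$. Applying Proposition~\ref{prop:bochner} and letting $\epsilon\to0$ proves \eqref{eq:iso}.

\medskip\noindent
\textbf{Step 2: the second Betti number}.
Take $\hat M=M$. Every cocycle is bounded, and by \eqref{eq:iso} it vanishes on all cycles. This proves (i).

\medskip\noindent
\textbf{Step 3: hyperbolicity}.
Let $\hat M$ be the universal cover. Every finite real one-cycle is of the form $\partial B$. Its filling norm is the infimum of $\|B'\|_{\ell^1}$ over the finite chains $B'$ with $\partial B'=\partial B$. By the Hahn--Banach theorem, this equals the supremum of $u(B)$ over the two-cochains $u$ with $\|u\|_{\ell^\infty}\leq1$ which vanish on all finite two-cycles. Such cochains are cocycles. By \eqref{eq:iso}, the filling norm is at most $C\|\partial B\|_{\ell^1}$.

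By a theorem of Gersten and Mineyev (see \cite{Ger,Min}), the fundamental group of a finite complex is word hyperbolic if real one-cycles in the universal cover satisfy such a linear isoperimetric inequality. This proves (ii).

\medskip\noindent
\textbf{Step 4: surface subgroups}.
Hyperbolic groups do not contain $\Z^2$. After passing to a subgroup of index two, it remains to exclude a subgroup $\Gamma\cong\pi_1(S)$, where $S=\mathbb H^2/\Gamma$ is a closed oriented hyperbolic surface.

Let $\hat M$ be the cover with fundamental group $\Gamma$. Choose a $\Gamma$-equivariant map from the vertices of the universal cover of $M$ to $\mathbb H^2$, and extend it by straight simplices. It descends to a map $p:\hat M\to S$ which induces an isomorphism on fundamental groups. Let $u$ assign to a two-simplex the signed area of its straight image. Then $u$ is a cocycle bounded by $\pi$, and it represents the pullback of the area class of $S$.

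Since $S$ is two-dimensional, the inverse isomorphism is induced by a map $S\to\hat M$. Its composition with $p$ is homotopic to the identity, because $S$ is aspherical. The image of $[S]$ is thus represented by a finite cycle $B$ with $u(B)=\operatorname{Area}(S)>0$. This contradicts \eqref{eq:iso} and proves (iii).
\end{proof}

\end{document}
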